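\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LocCut}{\textsc{LocalCut}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Lab}{\textsc{Label}}
\newcommand{\peb}{\mathsf{peb}}
\newcommand{\sig}{\mathsf{sig}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The Communication Complexity of Local Max-Cut}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The edges of a simple, unweighted graph on $n$ vertices are partitioned between Alice and Bob. They want to find a locally optimal cut: one in which every vertex has at least half of its neighbors on the other side. Such a cut always exists, greedy improvement finds one in polynomial time, and it can be verified with $O(n\log n)$ bits.

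We prove that finding one requires $n^{2-o(1)}$ bits of randomized communication. For graphs of maximum degree $\Delta$ the bound is $n\Delta^{1-o(1)}$. Thus, at every density, sending the whole graph is nearly optimal. For odd $\Delta$ the bound holds even for the easier task, which is solvable by a theorem of Lov\'asz, of splitting the vertices into two parts that induce subgraphs of maximum degree at most $\lfloor\Delta/2\rfloor$.

We give two applications. First, a semi-streaming algorithm needs $n^{1-o(1)}$ passes to find a locally optimal cut. Second, learning a pure Nash equilibrium of an unweighted cut game requires $n^{1-o(1)}$ rounds of play, or $n^{2-o(1)}$ queries to the potential. All these exponents are optimal.
\end{abstract}

\section{Introduction}

The textbook example of local search is the following algorithm for Max-Cut. Start from any cut, and as long as some vertex has more neighbors on its own side than on the other, move it. Each move enlarges the cut, so in an unweighted graph the process stops after at most $|E|$ moves. The outcome is called a \emph{locally optimal cut}, or an \emph{unfriendly partition}.

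Sch\"affer and Yannakakis \cite{SY} proved that finding such a cut is PLS-complete for weighted graphs and P-complete for unweighted graphs. In the distributed LOCAL model, Balliu et al.\ \cite{Balliu} recently gave an algorithm with $O(\Delta^2\log^6 n)$ rounds and a lower bound of $\Omega(\min\{\Delta,\sqrt n\})$ rounds. These results do not say how much information about the graph is needed. We study this question in the standard two-party model for graph problems.

\medskip\noindent
\textbf{Definition:} In the problem $\LocCut(n)$, Alice and Bob hold disjoint edge sets whose union is a simple graph on the vertex set $[n]$. They must find a cut in which every vertex has at least half of its neighbors on the other side.
\medskip

Several related problems need only $\tilde O(n)$ bits. These include maximal independent set \cite{ACGMW}, $(\Delta+1)$-coloring \cite{ACKcol,FM}, and finding a cut within a factor $1-\varepsilon$ of the \emph{global} optimum \cite{AG}. Computing the global optimum exactly needs $\Omega(n^2)$ bits \cite{Bachrach,KPSY}, but that bound does not transfer to local optima. A local optimum always exists, and Alice can help Bob verify it by sending two counts per vertex. So it cannot serve as a certificate that two sets of size $n^2$ are disjoint. To our knowledge, neither a lower bound of $n^{1+\Omega(1)}$ nor a protocol of cost $n^{2-\Omega(1)}$ was known for $\LocCut(n)$.

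The closest earlier work is that of Babichenko, Dobzinski and Nisan \cite{BDN}. They reduce from the pebbling problem of G\"o\"os and Pitassi \cite{GP} to show that finding a local maximum of $f_A+f_B$ on the $n$-dimensional hypercube requires $\Omega(2^{n/2})$ bits. Their functions are tables with $2^n$ entries. A cut function is quadratic and has unit coefficients, so their bound does not apply to it. We determine the exponent for cut functions.

\begin{maintheo}\
\begin{enumerate}
\item The randomized communication complexity of $\LocCut(n)$ is $n^{2-o(1)}$.
\item On graphs of maximum degree at most $\Delta\le n/3$, the problem requires $n\Delta^{1-o(1)}$ bits, where $o(1)$ tends to zero as $\Delta$ grows.
\item For odd $\Delta$, the same bound holds for finding a cut in which every vertex has at most $\lfloor\Delta/2\rfloor$ neighbors on its own side.
\end{enumerate}
\end{maintheo}

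Item 3 concerns the two-color case of Lov\'asz's theorem \cite{Lovasz}, which says that for every $k$ there is a $k$-coloring in which each vertex has at most $\lfloor\Delta/k\rfloor$ neighbors of its own color. The opposite case, $k=\Delta+1$, takes only $O(n)$ bits \cite{FM}. Also, if $\Delta/2+O(\sqrt{\Delta\log n})$ such neighbors are allowed, then a random cut succeeds with no communication.

As in \cite{BDN}, the hardness of local search is derived from a pebbling problem. Ours lives on a binary tree of height $h$. Each node has a hidden label, which is a function of the labels of its children, and finding the label of the root requires $\Omega(4^h)$ bits. We build a graph with $2^{h+o(h)}$ vertices in which local search pebbles this tree, so that every local optimum displays the label of the root.

The main difficulty is the absence of weights. A pebble at height $j$ replaces two pebbles at height $j-1$, so it must be worth at least about $2^j$ cut edges. It must earn this reward only if its label is correct. But correctness depends on one entry of each player's input, and the graph has room for only $2^{o(h)}$ edges per entry. We therefore store the inputs in a locally decodable code and decode the relevant entry $2^j$ times in parallel. The symbols that are read together lie on an induced matching of a Ruzsa--Szemer\'edi graph, so the decodings do not interfere. Finally, the decoder can be run forwards or backwards under a weak force. This allows the two light pebbles to steer the much heavier mechanism that verifies their parent.

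The theorem has consequences in two other models.

\subsection{Graph Streams}

A semi-streaming algorithm reads the edges in several passes and uses $\tilde O(n)$ bits of memory. Polynomial lower bounds on the number of passes are known for a few problems that have simple greedy algorithms. The lexicographically first maximal independent set and the degeneracy both require $\tilde\Omega(n^{1/3})$ passes \cite{ACKpass,AGLMM}. For locally optimal cuts we get a nearly linear bound, even though the algorithm may output any solution.

\begin{theo}\label{thm:stream}
If a randomized algorithm finds a locally optimal cut using $R$ passes over an insertion-only edge stream and $S$ bits of memory, then $RS\ge n^{2-o(1)}$. In particular, semi-streaming algorithms need $n^{1-o(1)}$ passes.
\end{theo}

The exponent of the product $RS$ is optimal, since the graph can be stored in one pass. This is the sense in which the streaming bound is optimal; we do not claim a matching algorithm for every value of $S$.

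\subsection{Cut Games}

In the cut game of a graph, each vertex is a player who chooses a side, and the payoff is the number of neighbors on the other side. This is a basic example of a potential game \cite{FPT}. The potential is the size of the cut, and the pure Nash equilibria are the locally optimal cuts.

Suppose that the graph is unknown. With $\tilde O(n)$ queries to the potential, also known as cut queries, one can find a minimum cut \cite{RSW} or a nearly maximum cut \cite{PRW}. Finding an equilibrium is almost as hard as learning the whole game.

\begin{theo}\label{thm:game}
Finding a pure Nash equilibrium of an unknown unweighted cut game with $n$ players requires $n^{2-o(1)}$ cut queries. If an algorithm instead chooses a strategy profile in each round and observes the payoffs of all players, then it needs $n^{1-o(1)}$ rounds. Both bounds hold for randomized algorithms.
\end{theo}

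\section{Locally Optimal Cuts}

We write $CC$ for the public-coin communication complexity with error $1/3$ and any number of rounds. Only Bob needs to know the output.

Let $\Delta=2D+1$ be odd. In the problem $\Split(n,\Delta)$, the players hold disjoint edge sets whose union is a simple graph on $[n]$ of maximum degree at most $\Delta$. They must find a cut in which every vertex has at most $D$ neighbors on its own side.

\begin{theorem}\label{thm:main}
There are constants $C$ and $\Delta_0$ such that for every odd $\Delta\ge\Delta_0$ and every $n\ge3\Delta$,
\[
CC(\Split(n,\Delta))\ \ge\ n\Delta\cdot2^{-C\sqrt{\log\Delta\,\log\log\Delta}}.
\]
\end{theorem}

This is item 3 of the Main Theorem. Every locally optimal cut solves $\Split$, so item 2 follows, using $\Delta-1$ when $\Delta$ is even. For item 1, take the largest odd $\Delta\le n/3$. As for upper bounds, Alice can send all her edges with $O(\min\{n^2,n\Delta\log n\})$ bits.

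\section{Proof of Theorem \ref{thm:main}}

Throughout, $h$ is a sufficiently large integer. We start from a problem $\Lab_h$ on a binary tree of height $h$ and reduce it to $\Split$ in four steps.

\paragraph{Step 1} We construct programs that check one entry of the input many times in parallel, without interference.

\paragraph{Step 2} We assemble these programs into a network with signed edges and weighted units. Every stable state of the network reveals a solution of $\Lab_h$.

\paragraph{Step 3} We remove the weights and the signs. This leaves a simple graph with a quota at each vertex.

\paragraph{Step 4} We remove the quotas.

\subsection{Starting Point: Labeling a Tree}

Consider the complete binary tree whose leaves have height $0$ and whose root has height $h$. A \emph{label} of a node of height $j$ is a vector in $\F_2^{h+1+j}$. Given labels $\alpha$ of a left child and $\alpha'$ of its right sibling, their \emph{merge} is the following label of the parent:
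\[
\alpha*\alpha'=(\alpha+\alpha',\ \alpha'_1).
\]

In the problem $\Lab_h$, for every node $v$ and every label $\alpha$ of $v$, Alice holds $A_v(\alpha)\in\{0,1,2\}$ and Bob holds $B_v(\alpha)\in\{0,1,2\}$. The label $\alpha$ is \emph{true} at $v$ if $A_v(\alpha)=B_v(\alpha)$. The players are promised that every leaf has a true label, and that the merge of true labels of two siblings is true at their parent. They must output a true label of the root.

We use the lower bound for unique disjointness \cite{Razborov}: deciding whether Alice's set $X\subseteq[N]$ and Bob's set $Y\subseteq[N]$ are disjoint, under the promise $|X\cap Y|\le1$, requires $\Omega(N)$ bits of randomized communication. The symmetry argument below is that of G\"o\"os and Pitassi \cite{GP}, which builds on \cite{Zhang,HN}.

\begin{proposition}\label{pro:label}
For every $t\ge1$, solving $t$ instances of $\Lab_h$, all correctly with probability at least $2/3$, requires $\Omega(t4^h)$ bits.
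\end{proposition}

\begin{proof}
Let $I$ be the set of pairs $e=(\ell,\delta)$, where $\ell$ is a leaf and $\delta\in\F_2^{h+1}$ has $\delta_1=1$. Then $|I|=4^h$. We first turn two sets $X,Y\subseteq I$ with $|X\cap Y|\le1$ into one instance.

The players publicly choose a uniform label $\lambda_\ell$ for every leaf, and define $\lambda_v$ at the other nodes by merging. For $e=(\ell,\delta)$, let $\lambda^e$ be the labeling obtained in the same way after adding $\delta$ to $\lambda_\ell$. If $\ell$ is not in the subtree of $v$, then $\lambda^e_v=\lambda_v$. Otherwise, by induction on the height $j$ of $v$,
\[
\lambda^e_v=\lambda_v+(\delta,\kappa_1,\dots,\kappa_j),
\]
where $\kappa_i=1$ if and only if the ancestor of $\ell$ at height $i-1$ is a right child. Hence the labels $\lambda_v^e$, over all $e$ whose leaf is in the subtree of $v$, differ from each other and from $\lambda_v$.

Alice sets $A_v(\alpha)=0$ if $\alpha\in\{\lambda_v\}\cup\{\lambda^e_v:e\in X\}$, and $A_v(\alpha)=1$ otherwise. Bob sets $B_v(\alpha)=0$ if $\alpha\in\{\lambda_v\}\cup\{\lambda^e_v:e\in Y\}$, and $B_v(\alpha)=2$ otherwise. Then, independently for each $(v,\alpha)$, they apply one public random permutation of $\{0,1,2\}$ to both entries.

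If $X\cap Y=\emptyset$, the only true label at $v$ is $\lambda_v$. If $X\cap Y=\{e\}$, the set of true labels is $\{\lambda_v,\lambda_v^e\}$. The promise holds in both cases, because at most one of any two siblings has two true labels.

In the second case, given $\lambda$, the instance is uniform among those with these sets of true labels. The map $\lambda\mapsto\lambda^e$ is an involution that preserves both the distribution of $\lambda$ and these sets. So a protocol that sees only the instance outputs $\lambda_{\rm root}$ and $\lambda^e_{\rm root}$ with equal probability. This probability is at most $1/2$.

Now take an input of unique disjointness over $[t]\times I$, and build $t$ instances with independent randomness. Solve them, and accept if in each instance the output is its $\lambda_{\rm root}$. Disjoint sets are accepted with probability at least $2/3$, and intersecting sets with probability at most $1/2$. A constant number of repetitions decides unique disjointness.
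\end{proof}

\subsection{Step 1: Reading an Entry Many Times}

Number the nodes of height $j$ by $\nu(v)\in\{0,\dots,2^{h-j}-1\}$. The \emph{address} $(\alpha,v)$ is the label $\alpha$ followed by the $h-j$ bits of $\nu(v)$. At every height, the addresses are exactly the strings in $\{0,1\}^{2h+1}$.

Let $d=\lceil\sqrt{h/\log h}\,\rceil$ and $\rho=\lceil h/d\rceil$. Fix a prime $p$ with $d2^\rho<p\le2d2^\rho$, and let $Q=2dp^2(2p)^d+1$. Since $(2p)^d\le(4d)^d2^{h+d}$, we have
\begin{equation}\label{eq:size}
2^h\le p^d,\qquad p=2^{O(\sqrt{h\log h})},\qquad Q=2^{h+O(\sqrt{h\log h})}.
\end{equation}

A \emph{configuration} consists of a \emph{position} $z\in\Z_Q$ and a \emph{sum} in $\F_p$. A \emph{program} is given an address $a$ and changes a configuration by a sequence of steps of two kinds.
\begin{itemize}
\item A \emph{routing step} is specified by an index $i$ and two permutations $\pi_0,\pi_1$ of $\Z_Q$. It replaces $z$ by $\pi_{a_i}(z)$.
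\item A \emph{reading step} is specified by an earlier routing step, called its \emph{row step}, and a partial function $M$ from $\Z_Q^2$ to $\F_p$. It adds $M(z',z)$ to the sum, where $z'$ was the position just before the row step.
\end{itemize}
\emph{Run $r$} is the execution that starts from $(r,0)$. For a fixed address, different runs have different positions at all times.

\begin{lemma}\label{lem:program}
Let $1\le j\le h$ and $k=2^j$. There is a program with $L=2(p-1)(12h+13)+2h+1$ steps in which only the functions $M$ depend on the input, and each of them is known to one of the players. For every address $(\alpha,v)$ of height $j$, the runs $0,\dots,k-1$ satisfy:
\begin{enumerate}
\item At a reading step, let $z$ be the position of run $r$, and let $z'$ be the position of run $r'$ just before the row step. Then $M(z',z)$ is defined if and only if $r=r'$.
\item Run $r$ ends at position $r+k\nu(v)$. Its final sum is $0$ if and only if $\alpha$ is true at $v$.
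\end{enumerate}
\end{lemma}

\begin{proof}
We combine the decoding of polynomials along lines \cite{BF} with the induced matchings that Ruzsa and Szemer\'edi \cite{RS} obtained from Behrend's sets \cite{Behrend}.

\emph{The code.} Let $w(a)$ be the integer written in the first $h+1$ bits of $a$. Cut the other $h$ bits into $d$ blocks of at most $\rho$ bits, and read them as a point $x(a)\in\{0,\dots,2^\rho-1\}^d\subseteq\F_p^d$. For each $0\le w<2^{h+1}$, Alice interpolates a polynomial $f^A_w$ on $\F_p^d$, of degree less than $2^\rho$ in each variable, so that
\[
f^A_{w(a)}(x(a))=A_v(\alpha)\qquad\text{for every address $a=(\alpha,v)$ of height $j$}.
\]
Bob defines $f^B_w$ in the same way. The total degrees are at most $p-2$, and a univariate polynomial of degree at most $p-2$ sums to zero over $\F_p$. Hence for every $r\in\F_p^d$,
\begin{equation}\label{eq:line}
\sum_{\tau\in\F_p\setminus\{0\}}\bigl(f^A_{w(a)}-f^B_{w(a)}\bigr)\bigl(x(a)+\tau r\bigr)=B_v(\alpha)-A_v(\alpha).
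\end{equation}

\emph{The storage.} For $s\in\F_p^d$, with coordinates viewed as integers in $[0,p)$, let
\[
\sigma(s)=\sum_{i=1}^ds_i(2p)^{i-1}+(2p)^d\sum_{i=1}^ds_i^2.
\]
The map $\sigma$ is injective, and $0\le\sigma(s)<Q/2$. If $\sigma(s)+\sigma(s')\equiv2\sigma(s'')\pmod Q$, then equality holds over the integers. Comparing digits in base $2p$ gives $s+s'=2s''$ and $\|s\|^2+\|s'\|^2=2\|s''\|^2$, and therefore $s=s'$. Define
\[
M^A\bigl(w+\sigma(s),w-\sigma(s)\bigr)=f^A_w(s),\qquad
M^B\bigl(w+\sigma(s),w-\sigma(s)\bigr)=-f^B_w(s),
\]
and leave all other entries undefined. Since $Q$ is odd, the pair of arguments determines $w$ and $s$.

\emph{The program.} Identify $\F_p^d$ with $\{0,\dots,p^d-1\}\subseteq\Z_Q$. One routing step can apply any fixed injective map, extended to a permutation of $\Z_Q$. With $2h+1$ routing steps, one per address bit, we can add any linear combination of the address bits, either in $\Z_Q$ or in $\F_p^d$.

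There is one phase for each $\tau\ne0$ and each player. Write $w=w(a)$. The phase first uses $6h+6$ routing steps to change the position as follows:
\[
r\ \to\ \tau r\ \to\ s=x(a)+\tau r\ \to\ \sigma(s)\ \to\ w+\sigma(s)\ \to\ -w-\sigma(s)\ \to\ w-\sigma(s).
\]
It then reads from that player's function $M^A$ or $M^B$, with the negation as the row step. Finally, it undoes its routing steps in reverse order. After the last phase, $2h+1$ more steps add $k\nu(v)$ to the position.

Item 2 follows from \eqref{eq:line}. For item 1, write $z=w-\sigma(s)$ and $z'=w+\sigma(s')$. If $r=r'$, the entry is defined. Conversely, if it is defined, then $z'-z=\sigma(s)+\sigma(s')$ is of the form $2\sigma(s'')$. Thus $s=s'$, and so $r=r'$.
\end{proof}

\subsection{Step 2: A Network that Pebbles the Tree}

\begin{definition}
A \emph{network} is a simple graph whose vertices are called \emph{units}. Each unit $y$ has a positive integer \emph{mass} $\mu(y)$ and a \emph{bias} $b(y)\in\frac12+\Z$. Each edge has a sign $s(x,y)\in\{-1,1\}$, and $s(x,y)=0$ for non-edges. In a \emph{state}, each unit is on (1) or off (0). The \emph{force} on $y$ is
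\[
\Phi(y)=b(y)+\sum_{x\text{ on}}s(x,y)\mu(x).
\]
The state is \emph{stable} if the units that are on are exactly those with positive force.
\end{definition}

This is a signed version of node-weighted Max-Cut \cite{Fotakis}. As in \cite{SY}, differences in weight determine the direction in which information flows. The goal of this step is the following.

\begin{proposition}\label{pro:network}
For every instance of $\Lab_h$, the network constructed below has total mass $2^{h+O(\sqrt{h\log h})}$. In each of its stable states, a fixed list of units spells a true label of the root.
\end{proposition}

\subsubsection{Needs and Conflicts}

We describe the network by giving each unit an initial bias, its \emph{base}, and then applying the following operations. The base is $1/2$ unless stated otherwise.
\begin{itemize}
\item \emph{$y$ needs $t$ units of $X$}, where all units of $X$ have the same mass $\mu$. We join $y$ to $X$ by positive edges and subtract $t\mu$ from its bias. If $t'$ units of $X$ are on, this contributes $(t'-t)\mu$ to $\Phi(y)$. The need is \emph{unmet} if $t'<t$ and \emph{exceeded} if $t'>t$. ``$y$ needs $x$'' is the case $X=\{x\}$, $t=1$.
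\item \emph{$y$ conflicts with $x$}. We join them by a negative edge.
\item \emph{$y$ needs $x=\beta$}. This means that $y$ needs $x$ if $\beta=1$, and that $y$ conflicts with $x$ if $\beta=0$. In both cases the contribution to $\Phi(y)$ is $0$ if $x=\beta$, and $-\mu(x)$ otherwise.
\end{itemize}
The \emph{load} of $y$ is the total mass of the units that are on and have a need involving $y$. The force on $y$ is its base, plus its load, plus the contributions of its own needs and conflicts. Therefore, in a stable state, a unit with base $1/2$ obeys two rules.
\begin{description}
\item[(On)] If none of its needs is unmet and no conflicting unit is on, then it is on.
\item[(Off)] Suppose that none of its needs is exceeded. If it has an unmet need for units of mass $\mu$, or a conflicting unit of mass $\mu$ is on, and $\mu$ is larger than its load, then it is off.
\end{description}

\subsubsection{The Construction}

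Set
\[
P=100L,\qquad c=P^4,\qquad m=c^2,\qquad g_j=(j+1)2^jP^3m,\qquad\eta_j=2P^2m+2j.
\]
Note that $P\ge100(2h+1)$, that $g_{-1}=0$, and that $g_j-2g_{j-1}=2^jP^3m$.

At each height below $h$, the left children form one \emph{station} and the right children form another. The root is a station by itself. The nodes of a station share the equipment that checks their labels.

Two nodes are \emph{compatible} if one lies in the subtree rooted at the sibling of the other. If $u$ is no higher than $w$, this is equivalent to $u$ lying in the subtree of the sibling of $w$. In particular, no node is compatible with itself or with an ancestor, and two nodes of the same station are never compatible.

\paragraph{Registers and readers.} A station of height $j\ge1$ has a \emph{register} of $2h+1$ \emph{bits} $a_1,\dots,a_{2h+1}$, each a unit of mass $Pm$. It also has $c$ \emph{banks}, each consisting of $c$ \emph{readers}. A reader implements the program of Lemma \ref{lem:program} with $k=2^j$. It has a \emph{driver} of mass $1$ and layers $1,\dots,2L$. Every unit in layer $i$ has mass $2m-i$ and needs the driver. Step $e$ of the program occupies two layers.
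\begin{itemize}
\item Layer $2e-1$ has one \emph{configuration unit} for each configuration. For $e=1$ we include only $(0,0),\dots,(k-1,0)$. For $e>1$, each configuration unit needs one of the arcs of layer $2e-2$ that lead to it.
\item Layer $2e$ consists of \emph{arcs}. Each arc leaves a unit of layer $2e-1$, called its \emph{tail}, and needs that unit.

At a routing step with index $i$, two \emph{routing arcs} leave each tail, one for each $\beta\in\{0,1\}$. The arc for $\beta$ needs $a_i=\beta$, and leads to the configuration obtained by applying $\pi_\beta$.

At a reading step, $p$ \emph{reading arcs} leave each tail, one for each $\xi\in\F_p$, and they conflict with each other. The arc for $\xi$ leads to the configuration obtained by adding $\xi$ to the sum. If its tail has position $z$, it also conflicts with every arc of the row step whose tail has a position $z'$ such that $M(z',z)$ is defined and differs from $\xi$.
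\end{itemize}
The driver is much lighter than the other units of the reader, yet it decides whether the runs advance or retreat. This is the principle of Bennett's weakly driven reversible computation \cite{Bennett}.

\paragraph{Collectors.} An arc of layer $2L$ \emph{accepts $v$} if it leads to $(r+k\nu(v),0)$ for some $0\le r<k$. Each internal node $v$ has one \emph{collector}, of mass $2m-2L-1$, in each bank of its station. The collector needs $ck$ of the arcs of that bank that accept $v$. It also needs the driver of the first reader of the bank.

\paragraph{Pebbles.} A node $v$ of height $j$ has a \emph{pebble} $\peb_v$ of mass $g_j$, and a \emph{signal} $\sig_v$ of mass $\eta_j$ that needs $\peb_v$. The pebbles of two distinct nodes conflict, unless the nodes are compatible or one is the parent of the other.

If $v$ is internal, then $\peb_v$ needs all $c$ collectors of $v$, and there are two more units. The \emph{relay} has mass $2g_{j-1}+1$ and needs $\sig_v$. The \emph{eraser} has mass $\eta_j-1$ and base $2g_{j-1}+\frac12$. It needs the relay and conflicts with the pebbles of the two children of $v$.

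\paragraph{Leaves.} Each of the two leaf stations has a \emph{candidate} of mass $P^2m$ for every pair $(\alpha,\xi)\in\F_2^{h+1}\times\{0,1,2\}$. The candidates of a station conflict with each other. For each $i\le h+1$ and $\beta\in\{0,1\}$, the station has a \emph{literal} $(i,\beta)$ of mass $Pm$, which needs one of its candidates with $\alpha_i=\beta$.

Each leaf $\ell$ has two \emph{filters}, each of mass $P^2m$ and base $P^2m+\frac12$, which need $\sig_\ell$. The first conflicts with the candidates $(\alpha,\xi)$ of its station for which $A_\ell(\alpha)\ne\xi$. The second conflicts with those for which $B_\ell(\alpha)\ne\xi$.

\paragraph{Control.} Let $v$ be a node of height $j\ge1$. For each child $u$ of $v$, each index $i$ of a label of $u$, and each $\beta\in\{0,1\}$, the node $v$ has a \emph{copy} of mass $3\cdot2^jPm$. The copy needs the signals of both children. If $u$ is internal, it also needs $a_i=\beta$ in the register of the station of $u$. If $u$ is a leaf, it instead needs the literal $(i,\beta)$ of that station.

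Bit $i$ of the address $(\alpha*\alpha',v)$ can be written as a function $\phi_{v,i}$ of one bit of $\alpha$ and one bit of $\alpha'$, possibly ignoring its arguments. For each $i\le2h+1$ and each $(\beta,\beta')\in\{0,1\}^2$, the node $v$ has two more units.
\begin{itemize}
\item A \emph{pusher} of mass $2m$ and base $Pm+\frac12$. It needs the two copies that assert that these two bits are $\beta$ and $\beta'$.
\item A \emph{checker} of mass $2^jPm$, which needs this pusher.
\end{itemize}
We call $\phi_{v,i}(\beta,\beta')$ the \emph{value} of these two units. Both of them also need $a_i=\phi_{v,i}(\beta,\beta')$ in the register of the station of $v$. Finally, each driver needs $2h+1$ of the checkers that belong to nodes of its station.

\subsubsection{The Stable States}

Fix a stable state. A node is \emph{pebbled} if its pebble is on. In a reader, the $k$ runs on the address currently held in the register trace $k$ disjoint \emph{paths}, each with one unit in every layer.

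\begin{lemma}\label{lem:reader}
The layers of every reader satisfy:
\begin{enumerate}
\item Every unit that is on lies on one of the $k$ paths.
\item If the driver is on, then all units on these paths are on.
\item If the driver and all collectors of the station are off, then all units are off.
\end{enumerate}
\end{lemma}

\begin{proof}
An arc is needed by at most one unit, so the load of an arc in layer $i$ is at most $2m-i-1$. Its needs cannot be exceeded. By (Off), an arc that is on has the following properties. Its tail is on. If it is a routing arc, it agrees with the register. If it is a reading arc, no conflicting arc is on, since such arcs have mass at least $2m-i$.

It follows that at most one arc leaving each configuration unit is on. By (Off), a configuration unit outside layer 1 is then off if all arcs leading to it are off. So every unit that is on ends a chain of units that are on, beginning in layer 1. This chain follows a run: its routing arcs agree with the register, and a reading arc with a wrong symbol would conflict with the chain's own arc at the row step. This proves item 1.

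No two units on the paths conflict. Indeed, their arcs have distinct tails, a run reads the correct symbols, and Lemma \ref{lem:program}(1) excludes conflicts between different runs. Item 2 now follows from item 1 and (On), by induction along each path.

For item 3, suppose that some unit is on, and take one in the last possible layer. Its load is zero, and by item 1 none of its needs is exceeded. Since its driver is off, this contradicts (Off).
\end{proof}

\begin{lemma}\label{lem:pebble}\
\begin{enumerate}
\item If $v$ is internal and its pebble or one of its collectors is on, then the register of its station holds an address $(\alpha,v)$ with $\alpha$ true at $v$.
\item The signal, relay and eraser of a node are each on if and only if the node is pebbled.
\item Every two distinct pebbled nodes are compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ have height $j$. If the register does not hold such an address, then no arc that accepts $v$ is on, by Lemmas \ref{lem:program}(2) and \ref{lem:reader}(1). The force on each collector of $v$ is then at most $\frac12+g_j-c2^jm<0$. Consequently, the force on $\peb_v$ is at most $\frac12+\eta_j-cm<0$. This proves item 1.

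The unit $\sig_v$ is needed by at most one relay, $4(2h+1)$ copies, and two filters. Its load is thus at most
\[
(2g_{j-1}+1)+4(2h+1)\cdot3\cdot2^{j+1}Pm+2P^2m\ <\ 2g_{j-1}+2^jP^3m=g_j.
\]
By the two rules, $\sig_v$ agrees with $\peb_v$. The relay has load at most $\eta_j-1$, so it agrees with $\sig_v$. The force on the eraser is at least $\frac12$ if the relay is on, and at most $-\frac12$ otherwise. This proves item 2.

The load of $\peb_v$ is at most $\eta_j$. This is less than the mass of any pebble, and less than the mass $\eta_j+1$ of the eraser of the parent of $v$. So by (Off), if $v$ is pebbled, then all conflicting pebbles and that eraser are off. By item 2, the parent is not pebbled. This proves item 3.
\end{proof}

Call an internal node \emph{ready} if both of its children are pebbled. At most one node is ready. Otherwise, take two ready nodes $v\ne v'$ with $v'$ no higher than $v$. A child of $v'$ would be compatible with both children of $v$, and so would lie in both of their subtrees.

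\begin{lemma}\label{lem:control}
The copies, pushers and checkers of a node that is not ready are off. If $v$ is ready, then there is an address $a^*=(\alpha^*,v)$, with $\alpha^*$ true at $v$, such that the following hold. Here $a$ is the content of the register of the station of $v$.
\begin{enumerate}
\item For each $i$, exactly one pusher of $v$ for bit $i$ is on, and its value is $a_i^*$.
\item A checker of $v$ for bit $i$ is on if and only if its pusher is on and $a_i=a_i^*$.
\item Each driver of the station is on if and only if $a=a^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The load of a copy is at most $4(2h+1)\cdot2m<Pm$, so a copy is on exactly when all three of its needs are met. The force on a pusher at height $j$ is at least $\frac12$ if both of its copies are on. Otherwise it is at most $Pm+\frac12+2^jPm-3\cdot2^jPm<0$. The load of a checker is at most $c^2=m$, so a checker is on exactly when both of its needs are met. In particular, all these units are off at nodes that are not ready.

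Let $v$ be ready and let $u$ be a child of $v$. We claim that the copies for $u$ that are on spell a true label of $u$. If $u$ is internal, this follows from Lemma \ref{lem:pebble}(1).

Suppose that $u$ is a leaf. A candidate has load at most $(h+1)Pm<P^2m$, so it is off whenever a conflicting unit is on. Thus at most one candidate of the station is on. The force on a filter is therefore at least $\frac12$ if its leaf is pebbled, and at most $P^2m+\frac12-\eta_0<0$ otherwise. So the filters that are on in this station are exactly those of $u$.

Some candidate is on: otherwise (On) would apply to $(\alpha,A_u(\alpha))$, where $\alpha$ is a true label of $u$. The candidate that is on conflicts with neither filter of $u$, so its label is true. Since only $v$ is ready, a literal has load at most $6Pm<P^2m$. Hence the literals that are on spell this label, and the claim follows.

Let $\alpha^*$ be the merge of the two labels. It is true by the promise, and items 1 and 2 follow from the first paragraph. The number of checkers that are on in the station equals the number of bits where $a$ and $a^*$ agree. By Lemmas \ref{lem:reader}(1) and \ref{lem:pebble}(1), the load of a driver comes from at most $2Lk$ path units and one collector, where $k=2^j$. It is at most $2m(2Lk+1)<kPm$, which is the mass of a checker. The two rules give item 3.
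\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:network}]
There are at most $2hc^2$ readers, each with at most $2LQp^2+1$ units of mass at most $2m$. The units of a node of height $j$ have total mass $2^jP^{O(1)}$, and there are $2^{h-j}$ such nodes. The candidates, literals and registers have total mass $2^hP^{O(1)}$. The total mass is therefore $QP^{O(1)}$, and the stated bound follows from \eqref{eq:size}.

By Lemma \ref{lem:pebble}(1), it remains to show that the root is pebbled. Suppose that it is not. Some node is pebbled, since otherwise (On) would apply to the pebble of any leaf. Let $u$ be a pebbled node of minimum height, with sibling $u'$ and parent $v$.

Any pebbled node $w\ne u,u'$ is compatible with $u$, and hence is strictly higher than $u$. The subtree of the sibling of $w$ then contains $v$. So $w$ is compatible with every node in the subtree of $v$.

If $u'$ is not pebbled, take a leaf $\ell$ in its subtree. This leaf is compatible with all pebbled nodes, so neither $\ell$ nor its parent is pebbled. No unit that conflicts with $\peb_\ell$ is on, contradicting (On). Hence $v$ is ready. Moreover, no node of the station of $v$ is pebbled, since it would be compatible with $v$. Let $a$ and $a^*$ be as in Lemma \ref{lem:control}.

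\emph{Case 1: $a=a^*$.} The drivers of the station are on. By Lemmas \ref{lem:reader}(2) and \ref{lem:program}(2), in each bank there are $ck$ arcs that accept $v$ and are on. So all collectors of $v$ are on. Every pebbled node is a child of $v$ or is compatible with $v$, so no unit that conflicts with $\peb_v$ is on. By (On), $v$ is pebbled, a contradiction.

\emph{Case 2: $a_i\ne a_i^*$ for some $i$.} The drivers of the station are off. Its collectors have load zero, and their needs are not exceeded, so they are off. By Lemma \ref{lem:reader}(3), all its arcs are off.

Consider the other neighbors of the bit $a_i$. The checkers for this bit are off by Lemma \ref{lem:control}. The copies that read this bit are off, because each needs the signal of a node of this station. The only neighbor that is on is therefore one pusher, whose value is $a_i^*$. The force on $a_i$ is $\frac12+2m$ if $a_i^*=1$, and $\frac12-2m$ if $a_i^*=0$. So $a_i=a_i^*$, a contradiction.
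\end{proof}

\subsection{Step 3: Removing Masses and Signs}

A \emph{graph with quotas} is a simple graph with an integer $\theta(y)$ at each vertex $y$. A state is \emph{stable} if every vertex $y$ is on exactly when at most $\theta(y)$ of its neighbors are on. All edges of such a graph act as conflicts, so we must simulate the positive edges of the network. For this we need some of its structure.

Call the arcs, pebbles, erasers, copies, checkers, filters and candidates \emph{even}. The remaining units are \emph{odd}: bits, drivers, configuration units, collectors, signals, relays, pushers and literals. An edge is \emph{exceptional} if it is positive and joins units of the same parity, or is negative and joins units of different parities.

\begin{lemma}\label{lem:stars}
The exceptional edges do not depend on the input, and they form disjoint stars, each of which is an induced subgraph of the network. The units in these stars have a fixed coloring $\chi$ by $\{1,\dots,10\}$ in which adjacent units have different colors.
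\end{lemma}

\begin{proof}
The exceptional edges are exactly the following.
\begin{itemize}
\item The edge between a signal and its relay.
\item The edges from a driver to the configuration units and collectors that need it. No two of these units are adjacent, and each needs only one driver.
\item The edges from a bit to the routing arcs, copies and checkers that need it to be $0$, and to the pushers that need it to be $1$.
\end{itemize}
In the last case, each of the listed units is adjacent to only one bit. No two of them are adjacent: a checker and its pusher have the same value, and the copies belong to nodes one level higher than the pushers.

The stars contain units of ten kinds: signals, relays, drivers, configuration units, collectors, bits, routing arcs, copies, checkers and pushers. No two units of the same kind in this list are adjacent, so we color by kind.
\end{proof}

\begin{lemma}\label{lem:quota}
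Without communication, the players can turn an instance of $\Lab_h$ into a graph with quotas on $N=2^{h+O(\sqrt{h\log h})}$ vertices. The vertices and quotas do not depend on the input, and the edges are partitioned between the players. In every stable state, a true label of the root can be read from a fixed list of vertices.
\end{lemma}

\begin{proof}
First interchange the meanings of on and off for all odd units. That is, substitute $1-y$ for each odd unit $y$, and negate the forces on the odd units. We obtain an equivalent network with the same masses and new half-integer biases, which we again denote by $b(y)$. The edges between units of different parities change sign. So the positive edges are now exactly the exceptional ones. All edges that depend on the input join two even units, so the new biases do not depend on the input.

\emph{The graph.} Let $\Lambda=2^{12}$. Replace each unit $y$ by a set $V_y$ of $\Lambda\mu(y)$ vertices, and each negative edge by a complete bipartite graph. If $y$ is in no star, give the vertices of $V_y$ the quota $\Lambda b(y)$.

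For a star $K$, let $V_K=\bigcup_{y\in K}V_y$ and $n_K=|V_K|$. For each $y\in K$, partition $V_y$ into \emph{groups} of size $q_y=2^{\chi(y)}$, and give its vertices the quota $n_K+\Lambda b(y)$. Join every two vertices of $V_K$, unless they are in the same group or come from adjacent units. Add a clique $Z_K$ of $n_K$ new vertices, each with quota $n_K-1$, and join it completely to $V_K$.

The stars are induced, so the graph is simple. Its size is at most $2\Lambda$ times the total mass. Each edge that depends on the input is determined by one player, who holds it. Alice holds all other edges.

\emph{The stable states.} Fix a stable state. Call a unit $y$ \emph{uniform} if all vertices of $V_y$ agree, and put
\[
T_y=\Lambda b(y)+\sum_xs(x,y)\cdot\#\{\text{vertices of $V_x$ that are on}\}.
\]
We claim that a vertex of $V_y$ is on exactly when $T_y\ge0$. If $y$ is in no star, this is just its quota condition.

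Consider a star $K$. Exactly $n_K$ vertices of $V_K\cup Z_K$ are on. If there were more, then some vertex of $Z_K$ would be on with at least $n_K$ neighbors on. If there were fewer, then some vertex of $Z_K$ would be off with at most $n_K-1$ neighbors on.

The vertices of a group have the same neighbors and quota, so they agree. Let $\epsilon\in\{0,1\}$ be the state of a group of $V_y$, where $y\in K$. Each of its vertices has exactly $n_K-q_y\epsilon-(T_y-\Lambda b(y))$ neighbors that are on. Hence
\begin{equation}\label{eq:group}
\epsilon=1\quad\Longleftrightarrow\quad T_y+q_y\epsilon\ge0.
\end{equation}

We now prove the claim by induction on $\chi(y)$. A neighbor of $y$ that is in no star, or has a smaller color, is uniform and contributes a multiple of $\Lambda$ to $T_y$. A neighbor with a larger color contributes a multiple of its group size, and hence of $2q_y$. Also $\Lambda b(y)$ is a multiple of $2^{11}$. So $T_y$ is a multiple of $2q_y$. Either $T_y\ge0$ or $T_y\le-2q_y$, and \eqref{eq:group} gives the claim.

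Thus all units are uniform, and they define a state of the network in which $T_y=\Lambda\Phi(y)\ne0$. This state is stable, and Proposition \ref{pro:network} applies.
\end{proof}

\subsection{Step 4: From Quotas to Cuts}

We enforce the quotas by edges to vertices whose sides are forced. Complete bipartite layers are used in a similar way to force sides in \cite{Balliu}.

\begin{lemma}\label{lem:cut}
Let $H$ be a graph with public quotas on $N$ vertices, whose edges are partitioned between the players. Let $D\ge2N+4$ and $\Delta=2D+1$. Without communication, the players can extend $H$ to an instance of $\Split(3\Delta,\Delta)$ such that every solution determines a stable state of $H$.
\end{lemma}

\begin{proof}
Clipping the quotas to $[-1,N]$ does not change the stable states. Add sets of vertices $X$, $Y$ and $W$, with $|X|=|W|=D+1$ and $|Y|=2D+1$. Join $X$ completely to $Y$. Join each vertex of $W$ to $D+1$ vertices of $Y$, spreading these edges evenly so that each vertex of $Y$ receives at most $D/2+2$ of them. Join each vertex $y$ of $H$ to $D-\theta(y)$ vertices of $W$. Alice holds all these edges.

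Partition $Y$ into $Y_A$ and $Y_B$, with $|Y_B|=N$. Let $\deg_A(y)$ and $\deg_B(y)$ be the degrees of $y$ in the two players' parts of $H$. Bob joins $y$ to $N-\deg_B(y)$ vertices of $Y_B$. Alice joins $y$ to $D+1+\theta(y)-N-\deg_A(y)$ vertices of $Y_A$. The latter number lies between $0$ and $D+1\le|Y_A|$.

Every vertex of $H$ or $X$ now has degree exactly $\Delta$. A vertex of $Y$ has degree at most $(D+1)+(D/2+2)+N\le\Delta$, and a vertex of $W$ has degree at most $D+1+N\le\Delta$. There are $N+4D+3\le3\Delta$ vertices, and we pad with isolated ones.

Take any solution. Call the side that contains the majority of $Y$ \emph{off}, and the other side \emph{on}. Each vertex of $X$ has at least $D+1$ neighbors that are off, so it is on. In the same way, all of $Y$ is off, and then all of $W$ is on.

A vertex $y$ of $H$ has $2D+1$ neighbors, so it is on exactly when at most $D$ of them are on. Exactly $D-\theta(y)$ of its neighbors outside $H$ are on. Hence $y$ is on exactly when at most $\theta(y)$ of its neighbors in $H$ are on.
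\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a constant $C_1$ such that the graph of Lemma \ref{lem:quota} has at most $2^{h+C_1\sqrt{h\log h}}$ vertices. Given a large $\Delta=2D+1$, take the largest $h$ for which this bound is at most $(D-4)/2$. Then
\[
2^h\ge\Delta\cdot2^{-O(\sqrt{\log\Delta\log\log\Delta})}.
\]
Let $t=\lfloor n/(3\Delta)\rfloor$. Given $t$ instances of $\Lab_h$, the players apply Lemmas \ref{lem:quota} and \ref{lem:cut} to each. They take the disjoint union of the resulting graphs and pad it with isolated vertices. A solution of this instance of $\Split(n,\Delta)$ solves all $t$ instances. By Proposition \ref{pro:label},
\[
CC(\Split(n,\Delta))=\Omega(t4^h)\ge n\Delta\cdot2^{-O(\sqrt{\log\Delta\log\log\Delta})}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:stream} and \ref{thm:game}}

In both theorems the algorithm must succeed with probability at least $2/3$. The proofs are standard simulations, combined with item 1 of the Main Theorem.

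\begin{proof}[Proof of Theorem \ref{thm:stream}]
Order the stream so that Alice's edges precede Bob's. The players run the algorithm and hand over its memory whenever the owner of the next edge changes. After $2R-1$ messages of $S$ bits, Bob computes the cut from the final memory. Hence $RS\ge n^{2-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:game}]
The edge sets of Alice and Bob are disjoint. So the size of a cut, and the payoff of each vertex, is the sum of a number known to Alice and a number known to Bob. They can therefore answer a cut query with $O(\log n)$ bits, and simulate a round of play with $O(n\log n)$ bits. Both bounds follow.
\end{proof}

Both exponents in Theorem \ref{thm:game} are optimal. The $O(n^2)$ cuts with one or two vertices on one side determine the graph. So do the payoffs in the $n$ profiles that put a single player on one side.

\end{document}
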